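\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=3.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[theo]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\OO}{\mathcal O}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Wo}{\mathring W}
\newcommand{\nn}{\mathsf n}

\begin{document}

\title{The Macdonald index of class $\mathcal S$ chiral algebras from arcs and Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
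\maketitle

\begin{abstract}
We construct the $R$-filtration on the genus zero class $\mc S$ chiral algebras of type $A$ with maximal punctures, including all the $T_N$ algebras. We prove that the associated graded is the full algebra of functions on the arc space of the open Moore--Tachikawa variety, and that its character is the Macdonald index in the form proposed by Gadde, Rastelli, Razamat and Yan. The proof computes these functions on Hilbert schemes of points of spectral curves, using theorems of Haiman and an argument of Arinkin. As an application, the image of a geometric free field realization of one of these algebras is characterized by conditions in codimension one.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper identifies the classical limit of the genus zero class $\mc S$ chiral algebras of type $A$, and deduces that these vertex algebras compute the Macdonald index. We start from the formula that we wish to refine.

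Fix $N\geq 2$ and $b\geq 3$, and put $G=SL_N$. Let $V_b$ be the vertex algebra that Arakawa \cite{Ara} attaches to $G$ and a sphere with $b$ maximal punctures. For $b=3$ it is the chiral algebra of the theory $T_N$. It contains $b$ commuting affine algebras at the critical level, and its character is
\begin{equation}\label{schur}
\operatorname{tr}_{V_b}\big(q^{L_0}X\big)=\sum_\lambda\Bigg(\frac{q^{\langle\lambda,\rho\rangle}\,(q;q)_\infty^{N-1}}{\prod_{i<j}(1-q^{\lambda_i-\lambda_j+j-i})}\Bigg)^{b-2}\ \prod_{j=1}^b\ch\mathbb V_\lambda(X^{(j)}) .
\end{equation}
Here $\lambda$ runs over partitions with fewer than $N$ parts, $\mathbb V_\lambda$ is the Weyl module, $X=(X^{(1)},\dots,X^{(b)})$ is a tuple of diagonal matrices in $G$, and $(x;q)_\infty=\prod_{k\geq0}(1-xq^k)$.

In four dimensions, \eqref{schur} is the Schur index. It is the specialization $t=q$ of the \emph{Macdonald index}, which also records the $SU(2)_R$ charge. The following formula for the latter was proposed in \cite{GRRY}, see also \cite{GRR}:
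\begin{equation}\label{mac}
\mc I_b=\sum_\lambda t^{(b-2)\langle\lambda,\rho\rangle}\,\frac{\nu_\lambda}{\zeta_\lambda^{\,b-1}}\ \prod_{j=1}^bK(X^{(j)})\,P_\lambda(X^{(j)};q,t).
\end{equation}
Here $P_\lambda$ is the Macdonald polynomial. Writing $a$ and $l$ for the arm and leg of a box, we put
\begin{gather*}
c_\lambda=\prod_{\square\in\lambda}(1-q^{a}t^{l+1}),\qquad c'_\lambda=\prod_{\square\in\lambda}(1-q^{a+1}t^{l}),\qquad K(X)=\frac{(t;q)_\infty}{\prod_{i,j=1}^N(tX_i/X_j;q)_\infty},\\
\zeta_\lambda^{-1}=c_\lambda\prod_{i=1}^{N-1}(q^{\lambda_i}t^{N-i+1};q)_\infty,\qquad
\nu_\lambda^{-1}=c'_\lambda\prod_{i=1}^{N-1}(q^{\lambda_i+1}t^{N-i};q)_\infty .
\end{gather*}
The physics literature writes the same coefficients in terms of the value $P_\lambda(t^\rho)$ and the norm of $P_\lambda$.

The $R$-charge is not a grading of the vertex algebra. It is expected to define a filtration, the \emph{$R$-filtration}, and the problem is to construct this filtration and show that it gives \eqref{mac}. Let $\Wo_b$ be the open Moore--Tachikawa variety, recalled in Section \ref{MTsec}, and let $J_\infty\Wo_b$ be its arc space. Our main result is the following.

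\begin{theo}\label{main}
For all $N\geq2$ and $b\geq3$, the vertex algebra $V_b$ has a $G^b$-stable good filtration $F$, finite on each weight space, with the following properties.
\begin{enumerate}
\item There is a $G^b$-equivariant isomorphism of bigraded vertex Poisson algebras
\[ \gr V_b\cong\OO(J_\infty\Wo_b).\]
\item Put $R=L_0-p$ on $F^p/F^{p+1}$. Then
\[ \operatorname{tr}_{\gr V_b}\big(q^{L_0-R}\,t^{R}\,X\big)=\mc I_b .\]
\end{enumerate}
\end{theo}

Good filtrations are defined in Section \ref{filtsec}. Part (1) says that every regular function on the arc space is the symbol of a field in $V_b$. This is what one needs in order to recognize $V_b$ inside a larger algebra. In Corollary \ref{ffr} we deduce that, in any free field realization attached to an open subset of $\Wo_b$, the image consists exactly of the fields whose symbols stay regular along the boundary divisors, in a sense made precise there.

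The sections are organized as follows.
\begin{itemize}
\item Section \ref{prelim} recalls filtrations, the varieties $\Wo_b$, the algebras $V_b$, and the facts about Hilbert schemes that we use.
\item Section \ref{Rsec} constructs $F$ and an injection $\gr V_b\to\OO(J_\infty\Wo_b)$.
\item Section \ref{geosec} bounds the character of $\OO(J_\infty\Wo_b)$ by $\mc I_b$ and completes the proof.
\item Section \ref{appsec} gives examples and the application to free field realizations.
\end{itemize}

\subsection{Background}
The chiral algebras of class $\mc S$ were introduced in \cite{BLL,BPRR} and constructed in genus zero in \cite{Ara}. Song \cite{Son} proposed that the Macdonald index is the character of a filtration on the chiral algebra, and Beem and Rastelli \cite{BR} formulated the general properties of the $R$-filtration. Song's proposal has been tested to finite order in examples, see \cite{Son,WZ}. Two limits of Theorem \ref{main}(2) were known. The limit $t=q$ is \eqref{schur}. The limit $q=0$ is the Hall--Littlewood formula for the Hilbert series of the Moore--Tachikawa variety, which follows from the description in \cite{BFN}.

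A second line of work uses free fields. It was proposed in \cite{BoMR,BMR} that the $R$-filtration is induced from a free field realization attached to an open subset of the Higgs branch. Beem and Nair \cite{BN} proposed such realizations in class $\mc S$ for $SL_2$, and a sheaf-theoretic version appears for other vertex algebras in \cite{AKM}. Butson \cite[Section 5.3]{Bu} conjectured that the class $\mc S$ algebras of type $A$ with at most two punctures are kernels of screening operators attached to divisors in toric Calabi--Yau threefolds, and suggested an extension to more punctures. His proposal was our starting point. It raises the question of which fields in an ambient algebra belong to $V_b$, and Theorem \ref{main}(1) answers this at the level of symbols.

\subsection{Overview of results}
The vertex algebra part of the proof is short. The algebra $V_b$ is a BRST cohomology group, and Li's filtration on the BRST complex induces a filtration $F$ on it. Its associated graded embeds in $\OO(J_\infty\Wo_b)$. It therefore suffices to prove the coefficientwise bound
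\[ \ch\OO(J_\infty\Wo_b)\leq\mc I_b ,\]
or even this bound after multiplication by a series with non-negative coefficients. Indeed, $\mc I_b$ specializes to \eqref{schur} at $t=q$, so all the inequalities must then be equalities.

An arc in $\Wo_b$ consists of $b$ matrices over $\C[\![z]\!]$ with a common spectral curve, together with a linear functional on the tensor product of their spectral sheaves. We filter the functions of degree $n$ in this functional using the cells of the Hilbert scheme of $n$ points in the plane. The cell labelled by $\lambda$ contributes a tensor product of $b$ copies of one module $M_\lambda$, taken over a polynomial ring. We show that $M_\lambda$ is free over that ring and that its character is, up to normalization, $K\cdot P_\lambda$.

Several ideas here come from earlier work. The filtration by cells is an analogue for arcs of the filtration by orbits in the affine Grassmannian used for Coulomb branches. The Koszul computation in Proposition \ref{cells} is of the kind made by Scala \cite{Sca}. The first two steps of Proposition \ref{module} adapt Arinkin's proof that the Poincar\'e sheaf is Cohen--Macaulay \cite{Ari}. Products of Macdonald polynomials were related to Hilbert schemes by localization in \cite{CDDP}.

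The physical $R$-filtration has no independent mathematical definition. What we prove is that $F$ is a good filtration with the predicted character and the predicted relation to free fields. We treat type $A$, genus zero and maximal punctures, and we do not construct the screening operators proposed in \cite{Bu}.

\section{Preliminaries}\label{prelim}

\subsection{Filtrations and arc spaces}\label{filtsec}
Let $V$ be a vertex algebra graded by conformal weight. A \emph{good filtration} is a chain of graded subspaces $V=F^0\supset F^1\supset\cdots$ such that $\partial F^p\subset F^{p+1}$ and
\begin{equation}\label{good}
(F^p)_{(n)}F^{p'}\subset F^{p+p'-n-1}\quad(n\in\mathbb Z),\qquad (F^p)_{(n)}F^{p'}\subset F^{p+p'-n}\quad(n\geq0).
\end{equation}
Then $\gr V=\bigoplus F^p/F^{p+1}$ is a vertex Poisson algebra. The \emph{symbol} of $v\in F^p\setminus F^{p+1}$ is its class in $F^p/F^{p+1}$. Every vertex algebra has a canonical good filtration, the Li filtration \cite{Li}.

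We give the part of $F^p/F^{p+1}$ of conformal weight $h$ the degree $R=h-p$ and the weight $q^pt^R$. Condition \eqref{good} says that $R$ is subadditive in all products, and drops by at least one in the singular terms of an operator product expansion. These are the properties required of the $R$-filtration in \cite{BR}.

For a smooth variety $U$, the ring $\OO(J_\infty U)$ is the union of the rings of functions on the jet schemes of $U$. If $U$ is graded, we give $\partial^kf$ the weight $q^kt^{\deg f}$. We write $\ch$ for characters in the variables $q,t,X$, and $\leq$ for their coefficientwise comparison.

\subsection{Open Moore--Tachikawa varieties}\label{MTsec}
Let $\Phi$ be a regular $N\times N$ matrix with characteristic polynomial $\pi(y)$. Letting $y$ act by $\Phi$ makes $\C^N$ a free module $L_\Phi$ of rank one over $\OO_\pi=\C[y]/(\pi)$. Let $S\subset\mf g=\mf{sl}_N$ be the Kostant slice. The regular centralizer $J\to S$ is the smooth group scheme of elements of norm one in $\OO_\pi$.

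The symplectic variety $G\times S$ is the variety of pairs $(\Phi,\ell)$, where $\Phi\in\mf g$ and $\ell$ is a covector with
\[\det(\ell,\ell\Phi,\dots,\ell\Phi^{N-1})=1 .\]
An element $f\in J$ acts by $\ell\mapsto\ell f(\Phi)$. The Hamiltonian vector fields of the coordinates on $S$ form a basis of $\operatorname{Lie}J$. In the Kazhdan grading, $\Phi$ has degree $1$ and $\ell$ has degree $-(N-1)/2$. Following Ginzburg and Kazhdan (see \cite[Section 5]{BFN} and \cite{Bie}), put
\[ \Wo_b=\big((G\times S)\times_S\dots\times_S(G\times S)\big)/J^{(b)},\qquad J^{(b)}=\ker(J^b\to J).\]
This is a smooth symplectic variety, and the fibres of $\Wo_b\to S$ are $G^b$-orbits.

We need a linear model for it. Let $E_b$ be the variety of tuples $(\Phi_1,\dots,\Phi_b,Q)$, where the $\Phi_j\in\mf{gl}_N$ are regular with a common characteristic polynomial $\pi$, and $Q$ is a linear functional on
\[ L=L_{\Phi_1}\otimes_{\OO_\pi}\dots\otimes_{\OO_\pi}L_{\Phi_b}.\]
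Give $\Phi_j$ degree $1$ and $Q$ degree $(b-2)(N-1)/2$.

\begin{lemma}\label{model}
There is a $G^b$-invariant function $\delta$ on $E_b$, of degree zero and homogeneous of order $N$ in $Q$, such that $\Wo_b=\{\delta=1,\ \operatorname{tr}\Phi_j=0\}$ as a graded $G^b$-variety. The map
\[ \Wo_b\times\mathbb G_m\times\mathbb A^1\to\{\delta\neq0\},\qquad(\Phi_j,Q,x,s)\mapsto(\Phi_j+s,\ xQ),\]
is a $\mu_N$-torsor.
\end{lemma}

\begin{proof}
Let $\res:\OO_\pi\to\C$ take the coefficient of $y^{N-1}$. The pairing $\res(fg)$ is nondegenerate. Hence a cyclic covector $\ell_j$ for $\Phi_j$ has the form $\res\circ\,\epsilon_j$ for a unique isomorphism $\epsilon_j:L_{\Phi_j}\to\OO_\pi$. Given such covectors, every $Q$ has the form
\[ Q(a_1\otimes\dots\otimes a_b)=\res\big(f\,\epsilon_1(a_1)\cdots\epsilon_b(a_b)\big)\]
for a unique $f\in\OO_\pi$. Put $\delta=\det(f|\OO_\pi)\prod_j\det(\ell_j,\ell_j\Phi_j,\dots,\ell_j\Phi_j^{N-1})$.

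Replacing $\ell_j$ by $\ell_jf_j(\Phi_j)$ divides $f$ by $f_j$ and multiplies the $j$th determinant by $\det(f_j|\OO_\pi)$. So $\delta$ is well defined. Sending $(\Phi_j,\ell_j)_j$ to the functional with $f=1$ identifies $\Wo_b$ with the stated locus. Since $\res$ has degree $1-N$, each $\epsilon_j$ has degree $(N-1)/2$, which gives the degree of $Q$. The last assertion holds because $\delta$ is unchanged by $\Phi_j\mapsto\Phi_j+s$.
\end{proof}

\subsection{Chiral algebras of class $\mc S$}
Let $\mathbf W$ be the principal Drinfeld--Sokolov reduction of the chiral differential operators on $G$ at the critical level. It contains the generators $\mathsf p_2,\dots,\mathsf p_N$ of the Feigin--Frenkel centre. Put
\[ \mc C=\mathbf W^{\otimes b}\otimes\textstyle\bigwedge,\qquad d=\Big(\sum_{i,j}\mu_{ij}\psi^*_{ij}\Big)_{(0)},\qquad\mu_{ij}=\mathsf p_i^{(j)}-\mathsf p_i^{(j+1)} .\]
Here $\bigwedge$ is the system of fermionic ghosts $\psi_{ij},\psi^*_{ij}$ for $2\leq i\leq N$ and $1\leq j<b$. They have cohomological degrees $-1,1$ and conformal weights $i,1-i$. By definition $V_b=H^0(\mc C,d)$. Other conventions twist some of the $b$ actions by the diagram automorphism, which does not affect the argument.

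\begin{theo}[\cite{Ara}]\label{ara}
For the Li filtration, $\gr\mathbf W\cong\OO(J_\infty(G\times S))$. The conformal weight induces the Kazhdan grading on $G\times S$, and the symbols of the $\mathsf p_i$ are coordinates on $S$. The vertex algebra $V_b$ is simple, and its character is \eqref{schur}.
\end{theo}

For $b\geq 3$, formula \eqref{schur} shows that the weight spaces of $V_b$ are finite dimensional.

\subsection{Hilbert schemes}
Give the coordinates $z,y$ on $\mathbb A^2$ the weights $q^{-1},t$. Let $H$ be the Hilbert scheme of $n\geq1$ points, and $B$ the tautological bundle, with fibre $\OO_Z$ at $Z$. Let $I_\lambda\in H$ be the fixed point at which $B$ has the basis
\begin{equation}\label{basis}
z^ky^{i-1},\qquad 0\leq k<\lambda_i .
\end{equation}
With $\nn(\lambda)=\sum(i-1)\lambda_i$, the weight of $\det B$ at $I_\lambda$ is $q^{-\nn(\lambda')}t^{\nn(\lambda)}$. Let $H_0\subset H$ be the locus of subschemes supported on the line $z=0$. Write $\C[\mathbf z,\mathbf y]=\OO((\mathbb A^2)^n)$. We use the following results.

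\begin{enumerate}
\item[(H1)] \cite{ES} The locus $H_0$ is the union of the attracting cells $C_\lambda$ of the points $I_\lambda$ for the action $(z,y)\mapsto(u^{-1}z,uy)$. The cells can be ordered so that initial unions are closed. Each is an affine space of dimension $n$, with coordinates of weights $q^at^{l+1}$ for $\square\in\lambda$. Its normal space at $I_\lambda$ has weights $q^{a+1}t^l$. The monomials \eqref{basis} form a basis of $B$ along $C_\lambda$.
\item[(H2)] \cite{Bri} The subschemes supported at exactly $k$ points form a locus of dimension $n+k$.
\item[(H3)] \cite{Hai1} The structure sheaf of the reduced fibre product $H\times_{\Sym^n\mathbb A^2}(\mathbb A^2)^n$ pushes forward to a vector bundle $\mc P$ on $H$, the Procesi bundle. It is an $S_n$-equivariant quotient of $\OO_H\otimes\C[\mathbf z,\mathbf y]$. Its fibre at $I_\lambda$ has Frobenius characteristic the modified Macdonald function $\tilde H_\lambda(q^{-1},t)$.
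\item[(H4)] \cite{Hai2} We have $R\Gamma(H,\mc P)=\C[\mathbf z,\mathbf y]$.
\end{enumerate}

Recall from \cite{Mac,Hai1} that $c_\lambda P_\lambda=t^{\nn(\lambda)}\tilde H_\lambda[(1-t)X;q,t^{-1}]$ and that $\omega\tilde H_\lambda(q,t)=q^{\nn(\lambda')}t^{\nn(\lambda)}\tilde H_\lambda(q^{-1},t^{-1})$, where $\omega$ is the usual involution on symmetric functions. Together these give
\begin{equation}\label{pleth}
(\omega\tilde H_\lambda)[(1-t)X;q^{-1},t]=q^{-\nn(\lambda')}\,c_\lambda\,P_\lambda(X;q,t).
\end{equation}

The next lemma is known, see \cite{Hai2,Sca}. We include the short proof.

\begin{lemma}\label{wedge}
The subbundles of $\mc P$ on which $S_n$, respectively $S_{n-1}$, acts by the sign are $\Lambda^nB$ and $\Lambda^{n-1}B$. For $f\in\C[z,y]$, the map $f\wedge:\Lambda^{n-1}B\to\Lambda^nB$ is, up to a nonzero constant, multiplication by $f(z_n,y_n)$ followed by antisymmetrization.
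\end{lemma}

\begin{proof}
Let $k=n$ or $n-1$. The polynomials that are alternating for $S_k$ are generated over $\C[\mathbf z,\mathbf y]^{S_n}$ by the determinants $\det(f_i(z_a,y_a))_{i,a\leq k}$. By (H3), these determinants generate the corresponding subbundle of $\mc P$. The map that sends $f_1\wedge\dots\wedge f_k$ to the determinant factors through $\Lambda^kB$ on the locus of distinct points, hence everywhere. It is then a surjection of vector bundles of the same rank. The last assertion is the Laplace expansion.
\end{proof}

\section{The $R$-filtration}\label{Rsec}

Give $\mc C$ its Li filtration, which is preserved by $d$ and by $G^b$. Define $F^pV_b$ to be the image of $H^0(F^p\mc C)$ in $V_b$. This filtration inherits \eqref{good} from $\mc C$.

\begin{prop}\label{inj}
The filtration $F$ is finite on each weight space of $V_b$. There is a $G^b$-equivariant injection of bigraded vertex Poisson algebras $\gr V_b\to\OO(J_\infty\Wo_b)$.
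\end{prop}

\begin{proof}
By Theorem \ref{ara}, $\gr\mc C$ is the tensor product of $\OO(J_\infty(G\times S)^b)$ with the exterior algebra on the $\partial^k\psi_{ij}$ and $\partial^k\psi^*_{ij}$. The induced differential is $d'+d''$. Here $d'$ is the Koszul differential $\partial^k\psi_{ij}\mapsto\partial^k\mu_{ij}$, and $d''$ is the Chevalley--Eilenberg differential of the commuting derivations $(\mu_{ij})_{(k)}$, $k\geq0$. In each filtration degree only finitely many ghost monomials occur, so this double complex is bounded there.

The $\partial^k\mu_{ij}$ are part of a coordinate system on $J_\infty S^b$, so they form a regular sequence. Therefore $H^{-1}(\gr\mc C)=0$, and $H^0(\gr\mc C)$ is the ring of functions on $J_\infty(G^b\times S)$ killed by all the $(\mu_{ij})_{(k)}$. These derivations span the Lie algebra of the group scheme $J_\infty J^{(b)}$ over $J_\infty S$. This group scheme is flat and its generic fibre is connected, so such functions are invariant under it. By descent,
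\[ H^0(\gr\mc C)=\OO(J_\infty\Wo_b).\]

Since $H^{-1}(\gr\mc C)=0$, the long exact sequences show that each map $H^0(F^{p+1}\mc C)\to H^0(F^p\mc C)$ is injective. They then give injections $F^pV_b/F^{p+1}V_b\to H^0(\gr^p\mc C)$, compatible with all the structures.

Finally, $\bigcap_pF^pV_b$ is an ideal by \eqref{good}. It does not contain the vacuum, whose symbol is the function $1$. Since $V_b$ is simple, this ideal is zero. The weight spaces are finite dimensional, so $F$ is finite on each of them.
\end{proof}

\section{Functions on the arc space}\label{geosec}

\subsection{Reduction to symmetric powers}
Let $\mc A=\OO(J_\infty\Wo_b)$. Scaling $Q$ by roots of unity gives a decomposition $\mc A=\bigoplus\mc A_{\bar n}$ over $\bar n\in\mathbb Z/N$. Let $\mc E_n\subset\OO(J_\infty E_b)$ be the subspace of functions that are homogeneous of order $n$ in $Q$. By Lemma \ref{model},
\begin{equation}\label{loc}
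\theta\cdot\ch\mc A_{\bar n}=\ch\ \bigcup_{k\geq0}\delta^{-k}\mc E_{n+kN},\qquad\theta=\frac1{(q;q)_\infty(t;q)_\infty}.
\end{equation}
The union is increasing, and the factor $\theta$ counts the variables $\partial^k\log x$ for $k\geq1$ and $\partial^ks$ for $k\geq0$.

Let $A=\C[p_{i,k}]$, with $1\leq i\leq N$ and $k\geq0$, be the ring of functions on arcs in the space of monic polynomials. The variable $p_{i,k}$ has weight $q^kt^i$. From now on we put
\[ \pi=y^N+\sum_{i,k}p_{i,k}z^ky^{N-i},\qquad\OO_\pi=A[\![z]\!][y]/(\pi),\qquad\Omega=\OO_\pi[z^{-1}]/\OO_\pi .\]
Thus $\OO_\pi$ is the ring of functions on the universal spectral curve over the disc.

Let $\mf X$ be the scheme of arcs $\Phi(z)\in\mf{gl}_N[\![z]\!]$ with $\Phi(0)$ regular. It is flat over $A$. Let $\mf X^b$ be its $b$-fold fibre product over $A$. Locally on $\mf X^b$, each $L_{\Phi_j}$ is a free module of rank one over the pullback of $\OO_\pi$, and so is their tensor product $L$. An arc in $E_b$ is a point of $\mf X^b$ together with a $\C[\![z]\!]$-linear map $Q:L\to\C[\![z]\!]$. The linear functions of $Q$ are the residues of $Q(a)\,dz$ for $a\in L[z^{-1}]/L$. Hence
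\begin{equation}\label{En}
\mc E_n=\Gamma\big(\mf X^b,\ \Sym^n(L\otimes_{\OO_\pi}\Omega)\big),
\end{equation}
with all weights multiplied by $\big(q^{-1}t^{(b-2)(N-1)/2}\big)^n$.

\subsection{The filtration by cells}
For a partition $\lambda$ of $n$, define
\[ Z_\lambda=\{(Z,\pi)\in C_\lambda\times\operatorname{Spec}A\ :\ \pi|_Z=0\}.\]
It is the zero scheme of a section of $B$. Since $z^n=0$ on $Z$, its equations involve only the $p_{i,k}$ with $k<n$.

Suppose that $\lambda$ has more than $N$ parts. Then $Z_\lambda$ is empty. Otherwise it would be stable under a contracting action and would contain $(I_\lambda,y^N)$, whereas $y^N\neq0$ on $I_\lambda$.

Suppose that $\lambda$ has at most $N$ parts. Then every monomial \eqref{basis} occurs in $\pi$ with a variable coefficient. By (H1), the equations of $Z_\lambda$ express these $n$ coefficients in terms of the other variables. So the section is regular, and $\OO(Z_\lambda)$ is a polynomial ring. Let $\bar\lambda=\lambda-(\lambda_N,\dots,\lambda_N)$. Adding a column of length $N$ multiplies $c_\lambda$ by $\prod_i(1-q^{\lambda_i}t^{N-i+1})$ and $c'_\lambda$ by $\prod_i(1-q^{\lambda_i+1}t^{N-i})$. We obtain
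\begin{gather}
\ch\OO(Z_\lambda)=\frac{1}{c_\lambda\prod_{i=1}^N(q^{\lambda_i}t^{N-i+1};q)_\infty}=\frac{\zeta_{\bar\lambda}}{(t;q)_\infty},\label{chZ}\\
\frac1{c'_\lambda}\ \leq\ \frac{1}{c'_\lambda\prod_{i=1}^N(q^{\lambda_i+1}t^{N-i};q)_\infty}=\frac{\nu_{\bar\lambda}}{(q;q)_\infty}.\label{chN}
\end{gather}

The ring $A\otimes\C[\mathbf z,\mathbf y]^{S_n}$ acts on $\Sym^n_A\Omega$. It also acts on $\OO(Z_\lambda)$, through the Hilbert--Chow map.

\begin{prop}\label{cells}
The module $\Sym_A^n\Omega$ has an exhaustive, well-ordered, increasing filtration by graded $A\otimes\C[\mathbf z,\mathbf y]^{S_n}$-submodules, with associated graded
\[ \bigoplus_\lambda\OO(Z_\lambda)\otimes U_\lambda,\qquad\ch U_\lambda=\frac{q^n\,t^{2\nn(\lambda)}}{c'_\lambda}.\]
The sum is over partitions of $n$ with at most $N$ parts, and the $U_\lambda$ are graded vector spaces.
\end{prop}

\begin{proof}
Consider the complex of local cohomology groups
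\[ \mc D^k=A\otimes H^n_{H_0}(H,\Lambda^kB),\qquad0\leq k\leq n,\]
with differential $\pi\wedge$. To see that it is well defined, let $\mf m$ be the ideal generated by the elementary symmetric functions of $z_1,\dots,z_n$. It cuts out $H_0$ as a set, so each local cohomology class is killed by a power of $\mf m$. Moreover $z^{nk}B\subset\mf m^kB$ by the Cayley--Hamilton theorem. So only finitely many terms of $\pi$ act nontrivially on a given class.

We first compute the top cohomology. By (H4),
\[ H^n_{H_0}(H,\mc P)=H^n_{(z_1,\dots,z_n)}\big(\C[\mathbf z,\mathbf y]\big)=\big(\C[z^{\pm1},y]/\C[z,y]\big)^{\otimes n}\otimes\sgn .\]
By Lemma \ref{wedge}, $H^n(\mc D)$ is the sign part of the quotient of $A\otimes H^n_{H_0}(H,\mc P)$ by the images of all the $\pi(z_a,y_a)$. That quotient is $\Omega^{\otimes_An}\otimes\sgn$. Hence $H^n(\mc D)=\Sym^n_A\Omega$.

Next we filter $\mc D$. Let $\mc F$ be a vector bundle on $H$. Each cell $C_\lambda$ is smooth, affine and of codimension $n$. So the local cohomology of $\mc F$ along $C_\lambda$ is concentrated in degree $n$. It is filtered by order of pole, with subquotients
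\begin{equation}\label{sub}
\Gamma\big(C_\lambda,\ \mc F\otimes\det\mc N\otimes\Sym^j\mc N\big),\qquad j\geq0,
\end{equation}
where $\mc N$ is the normal bundle. Ordering the cells as in (H1), we obtain a filtration of $H^n_{H_0}(H,\mc F)$ with subquotients \eqref{sub}, functorial in $\mc F$.

This filters the complex $\mc D$. Each subquotient is the Koszul complex of the section $\pi$ of $B$ on $C_\lambda\times\operatorname{Spec}A$, tensored with $\det\mc N\otimes\Sym^j\mc N$. The section is regular or nowhere vanishing, so the subquotient has cohomology only in degree $n$. It follows that $H^n(\mc D)$ is filtered, with subquotients
\[ \OO(Z_\lambda)\otimes_{\OO(C_\lambda)}\Gamma\big(C_\lambda,\ \det B\otimes\det\mc N\otimes\Sym^j\mc N\big).\]
Equivariant vector bundles on $C_\lambda$ are trivial, so we may take for $U_\lambda$ the fibre of $\det B\otimes\det\mc N\otimes\Sym\mc N$ at $I_\lambda$. By (H1), its character is
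\[ q^{-\nn(\lambda')}t^{\nn(\lambda)}\cdot q^{n+\nn(\lambda')}t^{\nn(\lambda)}/c'_\lambda .\qedhere\]
\end{proof}

\subsection{Macdonald polynomials from spectral sheaves}
Let $\lambda$ be a partition of $n$ with at most $N$ parts. A point of $Z_\lambda\times_A\mf X$ is a pair $(Z,\Phi)$ such that $Z$ lies on the spectral curve of $\Phi$. The restriction $L_\Phi|_Z$ is free of rank one over $\OO_Z$. Define a line bundle and a module by
\[ \Nm=\det(L_\Phi|_Z)\otimes\det(\OO_Z)^{-1},\qquad M_\lambda=\Gamma(Z_\lambda\times_A\mf X,\ \Nm).\]

\begin{prop}\label{module}
The module $M_\lambda$ is free over $\OO(Z_\lambda)$, and
\[ \ch M_\lambda=t^{-\nn(\lambda)}\,\frac{K(X)}{(t;q)_\infty}\,P_\lambda(X;q,t).\]
\end{prop}

\begin{proof}
Fix $D\geq n$. Let $\mf g_D$ be the space of $N\times N$ matrices $\Phi(z)$ whose entries are polynomials of degree less than $D$. Put $\pi_\Phi=\det(y-\Phi(z))$, and let $L_\Phi$ be the cokernel of $y-\Phi(z)$ on $\mathbb A^2$. On $H\times\mf g_D$ consider the complex of vector bundles
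\[ \mc K=\Big(\mc P\otimes\bigotimes_{a=1}^n\big[\C^N\xrightarrow{\,y_a-\Phi(z_a)\,}\C^N\big]\Big)^{\sgn},\]
in degrees $-n,\dots,0$. Its top cohomology is
\[ \mc M=\big(\mc P\otimes_{\C[\mathbf z,\mathbf y]}L_\Phi^{\boxtimes n}\big)^{\sgn}.\]

\emph{Step 1: $\mc K$ is a resolution.} The complex is exact outside the locus $\Sigma$ on which $\pi_\Phi$ vanishes at every point of the support of $Z$. Let $\Sigma'\subset\Sigma$ be the locus on which, in addition, some $\Phi(z_a)$ is not regular.

Fix $Z$, supported at $k$ points. The values of $\Phi$ at distinct $z$-coordinates are independent, since $D\geq n$. The characteristic polynomial map on matrices is flat, and regular matrices are dense in each of its fibres. So prescribing $j$ distinct eigenvalues of a matrix imposes $j$ conditions, or is impossible, and irregularity imposes at least one more. Thus the fibres of $\Sigma$ and $\Sigma'$ over $Z$ have codimension at least $k$ and $k+1$ in $\mf g_D$. By (H2),
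\[ \operatorname{codim}\Sigma\geq n,\qquad\operatorname{codim}\Sigma'\geq n+1 .\]

The acyclicity lemma \cite{PS} now shows that $\mc K$ is a resolution of $\mc M$. In particular $\mc M$ has projective dimension at most $n$. Its associated points therefore have codimension at most $n$, and lie outside $\Sigma'$.

\emph{Step 2: the support of $\mc M$.} Let $\mc Y\subset H\times\mf g_D$ be the subscheme defined by $\pi_\Phi|_Z=0$. Near a point at which all the $\Phi(z_a)$ are regular, choose a vector that is cyclic for all of them. It identifies $L_\Phi$ with $\OO/(\pi_\Phi)$ near $Z$. By Lemma \ref{wedge}, near such a point
\[ \mc M\cong\operatorname{coker}\big(\pi_\Phi\wedge:\Lambda^{n-1}B\to\Lambda^nB\big)=\det B|_{\mc Y}.\]
Multiplying the cyclic vector by a unit $f$ changes this identification by $\prod_af(z_a,y_a)=\det(f|\OO_Z)$. So on this open set $\mc M$ is canonically the line bundle $\det(L_\Phi|_Z)$ on $\mc Y$.

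It follows that the ideal of $\mc Y$ kills $\mc M$ at all its associated points, and hence kills $\mc M$. Thus $\mc M$ is a sheaf on $\mc Y$, and $\mc K$ is exact outside $\mc Y$.

\emph{Step 3: restriction to the cell.} Let $\mf c_D=\operatorname{Spec}\C[p_{i,k}:k<D]$, and let $Z_\lambda^D\subset C_\lambda\times\mf c_D$ be the affine space defined by the equations of $Z_\lambda$. Then
\[ \mc Y_\lambda:=\mc Y\cap(C_\lambda\times\mf g_D)=Z^D_\lambda\times_{\mf c_D}\mf g_D .\]
The zero fibre of $\mf g_D\to\mf c_D$ is a jet scheme of the nilpotent cone. It is an irreducible complete intersection, by Musta\c t\u a's theorem \cite[Appendix]{Mus}. By homogeneity and semicontinuity of fibre dimension, $\mf g_D\to\mf c_D$ is therefore flat, and the locus where $\Phi(0)$ is irregular has positive codimension in every fibre. In particular, $\mc Y_\lambda$ has pure codimension $n$ in $C_\lambda\times\mf g_D$.

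The restriction of $\mc K$ to $C_\lambda\times\mf g_D$ is exact outside $\mc Y_\lambda$, by Step 2. By the acyclicity lemma again, it resolves the restriction $\mc M_\lambda$ of $\mc M$. Hence $\mc M_\lambda$ is a maximal Cohen--Macaulay sheaf on $\mc Y_\lambda$. Since $Z^D_\lambda$ is smooth and $\mc Y_\lambda\to Z_\lambda^D$ is equidimensional, $\mc M_\lambda$ is flat over $Z^D_\lambda$.

\emph{Step 4: sections.} We claim that the locus in $\mc Y_\lambda$ where $\Phi(0)$ is irregular has codimension at least two. It has positive codimension in each fibre over $Z^D_\lambda$. It also lies over the closed subset of $Z^D_\lambda$ where $\pi(0,y)$ has a repeated root, and this subset is proper. Indeed, for distinct $s_1,\dots,s_N$, take
\[ \pi=\prod_i(y-s_i),\qquad Z=\bigsqcup_i\{y=s_i,\ z^{\lambda_i}=0\}.\]
The subscheme $Z$ flows to $I_\lambda$, so $(Z,\pi)\in Z^D_\lambda$. This proves the claim.

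Since $\mc M_\lambda$ is Cohen--Macaulay, its sections on $\mc Y_\lambda$ are the same as its sections on the locus where $\Phi(0)$ is regular. There it equals $\det(L_\Phi|_Z)$. Taking the direct limit over $D$, we see that $M_\lambda$ is flat over $\OO(Z_\lambda)$. It is graded and bounded below, so it is free.

The resolution $\mc K$ computes the character. The two-term complex $[\C^N\to\C^N]$ has character $(1-t)X$. By (H3) and \eqref{pleth}, the Euler characteristic of the fibre of $\mc K$ at $(I_\lambda,0)$ is $q^{-\nn(\lambda')}c_\lambda P_\lambda$. We multiply this by $\ch\OO(C_\lambda)=1/c_\lambda$ and by $\ch\OO(J_\infty\mf{gl}_N)=K(X)/(t;q)_\infty$. Dividing by the weight $q^{-\nn(\lambda')}t^{\nn(\lambda)}$ of $\det\OO_Z$ gives the result.
\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{bound}
We have $\theta\cdot\ch\mc A\leq\theta\cdot\mc I_b$.
\end{prop}

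\begin{proof}
Let $n\geq1$. Locally on $\mf X^b$, a generator of $L$ identifies $\Sym^n(L\otimes\Omega)$ with the pullback of $\Sym^n_A\Omega$. Since $\mf X^b$ is flat over $A$, the filtration of Proposition \ref{cells} pulls back to it.

A change of generator by a unit $f$ acts through the symmetric function $\prod_af(z_a,y_a)$. This preserves the filtration, and acts on the subquotients labelled by $\lambda$ through $\det(f|\OO_Z)$. So the local filtrations glue, and the associated graded sheaf is
\[ \bigoplus_\lambda\Nm^{\boxtimes b}\otimes U_\lambda ,\]
where $\Nm^{\boxtimes b}$ is a line bundle on $Z_\lambda\times_A\mf X^b$.

The scheme $Z_\lambda\times_A\mf X$ is flat, quasi-compact and separated over $Z_\lambda$, and $M_\lambda$ is free over $\OO(Z_\lambda)$. Applying flat base change to one factor at a time gives
\[ \Gamma\big(Z_\lambda\times_A\mf X^b,\ \Nm^{\boxtimes b}\big)=M_\lambda\otimes_{\OO(Z_\lambda)}\dots\otimes_{\OO(Z_\lambda)}M_\lambda .\]
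Global sections are left exact, and commute with increasing unions. So \eqref{En} gives
\[ \ch\mc E_n\leq\sum_\lambda\big(q^{-1}t^{(b-2)(N-1)/2}\big)^n\cdot\frac{q^nt^{2\nn(\lambda)}}{c'_\lambda}\cdot\frac{\prod_{j}\ch M_\lambda(X^{(j)})}{\big(\ch\OO(Z_\lambda)\big)^{b-1}} .\]
The last fraction is the character of a module, so its coefficients are non-negative.

We have $\langle\lambda,\rho\rangle=n(N-1)/2-\nn(\lambda)$, and $P_\lambda=P_{\bar\lambda}$ on $G$. By \eqref{chZ}, \eqref{chN} and Proposition \ref{module}, the term of $\lambda$ is at most $\theta$ times the term of $\bar\lambda$ in \eqref{mac}. The same formulas show that every term of $\theta\,\mc I_b$ has non-negative coefficients. For fixed $n$ the map $\lambda\mapsto\bar\lambda$ is injective. Hence $\ch\mc E_n$ is at most $\theta$ times the part of \eqref{mac} with $|\lambda|\equiv n\pmod N$.

This bound depends only on $\bar n$, so it also bounds the increasing union in \eqref{loc}. Summing over $\bar n\in\mathbb Z/N$ completes the proof.
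\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{inj} and \ref{bound},
\begin{equation}\label{chain}
\theta\cdot\ch\gr V_b\ \leq\ \theta\cdot\ch\mc A\ \leq\ \theta\cdot\mc I_b .
\end{equation}
Since $b\geq3$, the right side is a power series in $q$ and $t^{1/2}$ whose coefficients are Laurent polynomials in $X$. So we may put $t=q$ and $X=1$.

At $t=q$, the polynomial $P_\lambda$ is the Schur polynomial, and $K(X)P_\lambda(X)=\ch\mathbb V_\lambda(X)$. The hook length formula gives
\[ \zeta_\lambda=\nu_\lambda=(q;q)_\infty^{1-N}\prod_{i<j}(1-q^{\lambda_i-\lambda_j+j-i}).\]
Thus $\mc I_b$ specializes to \eqref{schur}. So does $\ch\gr V_b$, by Theorem \ref{ara} and the finiteness of $F$ on weight spaces.

The difference between the two ends of \eqref{chain} has non-negative coefficients and vanishes under this specialization. It is therefore zero. Cancelling $\theta$, we obtain $\ch\gr V_b=\ch\mc A=\mc I_b$. This is (2), and it shows that the injection of Proposition \ref{inj} is an isomorphism, which is (1).
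\end{proof}

\section{Examples and applications}\label{appsec}

\subsection{Higgs branches}
The Moore--Tachikawa variety $W_b=\operatorname{Spec}\OO(\Wo_b)$ is the Higgs branch of the class $\mc S$ theory. In type $A$ it is a normal affine variety, the Coulomb branch of a star-shaped quiver \cite[Section 5]{BFN}. The variety $\Wo_b$ is quasi-affine, so it is open in $W_b$ with complement of codimension at least two. Applying Hartogs' theorem on the jet schemes of the smooth locus $W_b^{\mathrm{sm}}$, we can restate Theorem \ref{main}(1) as follows.

\begin{corollary}
We have $\gr V_b\cong\OO(J_\infty W_b^{\mathrm{sm}})$. In particular $V_b/F^1V_b\cong\OO(W_b)$.
\end{corollary}

\begin{eg}
For $N=2$ and $b=3$, we have $W_3=(\C^2)^{\otimes3}$. We recover the identity
\[ \mc I_3=\prod_{\pm,\pm,\pm}\big(t^{1/2}x_1^{\pm1}x_2^{\pm1}x_3^{\pm1};q\big)_\infty^{-1}\]
for the index of the trifundamental hypermultiplet \cite{GRRY}.
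\end{eg}

\begin{eg}
For $(N,b)=(2,4)$ and $(3,3)$, Arakawa \cite{Ara} identifies $V_b$ with the simple affine vertex algebras $L_{-2}(D_4)$ and $L_{-3}(E_6)$, and $W_b$ with the closure of the minimal nilpotent orbit $\mathbb O_{\min}$. Each of these algebras therefore has a good filtration with associated graded $\OO(J_\infty\mathbb O_{\min})$ and with character the Macdonald index.
\end{eg}

\begin{eg}
The conformal vector of $V_b$ always lies in $F^1$. Its zero mode is $\partial$, so its class in $V_b/F^1=\OO(\Wo_b)$ is Poisson central. It is thus a constant of degree two, and so vanishes. The conformal vector therefore has $R\leq1$, as expected in four dimensions.
\end{eg}

Proposition \ref{module} also gives a positivity property of Macdonald polynomials.

\begin{corollary}
For every partition $\lambda$ with fewer than $N$ parts, $K(X)P_\lambda(X;q,t)/\zeta_\lambda$ is the character of a bigraded representation of $G$.
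\end{corollary}

\begin{proof}
Take the fibre of the free $\OO(Z_\lambda)$-module $M_\lambda$ at the origin, and shift its grading by $t^{\nn(\lambda)}$.
\end{proof}

\subsection{Free field realizations}
Let $U\subset\Wo_b$ be a nonempty open subset, stable under the grading. By a \emph{realization of $V_b$ on $U$} we mean the following data:
\begin{itemize}
\item a graded vertex algebra $\Pi$ with a separated good filtration, and an isomorphism of bigraded vertex Poisson algebras $\gr\Pi\cong\OO(J_\infty U)$;
\item a graded, filtered homomorphism $\iota:V_b\to\Pi$ such that $\gr\iota$ is restriction to $U$.
\end{itemize}
The case of interest is $U\cong T^*(\mathbb G_m^a\times\mathbb A^c)$, with $\Pi$ the algebra of chiral differential operators on $\mathbb G_m^a\times\mathbb A^c$. This is the type of free field algebra considered in \cite{BMR,BN,Bu}.

\begin{corollary}\label{ffr}
Let $\iota:V_b\to\Pi$ be a realization on $U$.
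\begin{enumerate}
\item The filtration $F$ is induced from $\Pi$, that is, $F^pV_b=\iota^{-1}(F^p\Pi)$.
\item Let $\Pi'\subset\Pi$ be a graded subspace containing $\iota(V_b)$. Suppose that no symbol of an element of $\Pi'$ has a pole along a divisor in $\Wo_b\setminus U$. Then $\Pi'=\iota(V_b)$.
\item If $U\to S$ is surjective, then $\iota(V_b)$ is the set of vectors in $\Pi$ on which $\mf g^{\oplus b}$ acts locally finitely.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) holds because $\gr\iota$ is injective.

For (2), let $v\in\Pi'$ be nonzero of conformal weight $h$, with symbol in filtration degree $p$. By Hartogs' theorem on a jet scheme, the symbol extends to $J_\infty\Wo_b$. By Theorem \ref{main}(1), it is the symbol of some $v'\in V_b$ of weight $h$. In particular $p\leq h$, since $\mc I_b$ involves no negative powers of $t$. Now $v-\iota(v')$ lies in $\Pi'\cap F^{p+1}\Pi$. Repeating this argument, we reach zero after finitely many steps.

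For (3), the locally finite vectors form a graded subspace containing $\iota(V_b)$. The symbol of such a vector lies in a finite dimensional space of functions that is stable under $\mf g^{\oplus b}$. The polar divisor of this space is $G^b$-stable, since a vector field transverse to one of its components would raise the maximal order of pole. A $G^b$-stable divisor in $\Wo_b$ is a union of fibres over $S$, and every fibre meets $U$. So there are no poles, and (2) applies.
\end{proof}

Part (1) says that $F$ agrees with the free field prescription of \cite{BoMR,BMR} in any such realization. Part (2) applies to descriptions by screening operators, such as those proposed in \cite{Bu}. To prove that $V_b$ is the joint kernel of a family of homogeneous operators on $\Pi$, it is enough to check that they kill $\iota(V_b)$ and that their leading terms detect a pole along each boundary divisor.

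\end{document}
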